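\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{exmp}{Example}
\newtheorem{asmp}{Assumption}

\def\E{\mathrm{E}}
\def\Pr{\mathrm{Pr}}
\def\T{\top}
\def\bR{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\vol{\mathrm{vol}}
\def\hat{\widehat}

\title{\bf\Large Empirical Likelihood for Nonmonotone Missing Data:\\ Efficient Inference under Missing at Random with Minimal Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that each unit reveals only some coordinates of a random vector, in patterns that need not be nested, and that the data are missing at random. Existing root-$n$ inference in this setting needs a parametric model or a structural restriction on the missingness. We give a nonparametric solution for arbitrary patterns and identify the smoothness it requires. Let $k$ be the largest number of coordinates seen in an incomplete pattern. Assume that the probability of a complete case is bounded below, and that the data have a density bounded above and below but otherwise arbitrary. If the pattern probabilities are H\"older smooth of order $\alpha>k/2$, we construct one probability distribution on the complete cases that estimates the mean of every square-integrable function with the semiparametric efficient variance. If $\alpha<k/2$, no estimator attains the root-$n$ rate. The construction turns each incomplete pattern into auxiliary moment constraints for empirical likelihood and enforces them sequentially. It never solves the integral equation that defines the efficient influence function. We also obtain a functional central limit theorem for the estimated distribution function and chi-squared likelihood ratio confidence regions.
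\end{abstract}

\section{Introduction}\label{sec:intro}

Incomplete records are routine in surveys, cohort studies and administrative data. They are usually analyzed under the assumption that the data are \textit{missing at random} (MAR): the probability of a missingness pattern depends only on the values which that pattern reveals \citep{Rubin1976}. When the patterns are nested, or \textit{monotone}, the mechanism factors into a sequence of regressions, and nonparametric inference is well understood. When different units miss different variables, no such factorization is available.

We consider a vector $X\in[0,1]^d$ with law $P$ and a random set $R\subseteq\{1,\ldots,d\}$ of observed coordinates. The data are $n$ independent copies of $O=(R,X_R)$. Let $\cR$ be the family of possible incomplete patterns, and let $\Delta$ indicate a complete case. The MAR assumption is
\begin{equation}\label{eq:mar}
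\Pr(R=r\mid X)=\pi_r(X_r)\quad(r\in\cR),\qquad
\Pr(\Delta=1\mid X)=\pi_0(X):=1-\sum_{r\in\cR}\pi_r(X_r).
\end{equation}
The targets are the means $Pf=\E\{f(X)\}$, the distribution function of $X$, and parameters defined by estimating equations.

The efficiency bound for this problem has been known since \citet{RRZ1994}. Attaining it without parametric assumptions has remained open, for two reasons. First, $\pi_r$ cannot be estimated by regressing the indicator of $R=r$ on $X_r$, because $X_r$ is itself missing for many units. Second, the efficient influence function solves an integral equation with no closed form. Available procedures therefore assume a known or parametric mechanism, a parametric law for $X$, or a special structure in the missingness. This leaves two questions. \textit{Is efficient root-$n$ inference possible under MAR with arbitrary patterns and no parametric model? If so, how much smoothness is needed?}

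We answer both with an idea that \citet{WWZ2025} introduced for prediction-powered inference. They let the unlabeled data act only through auxiliary moment constraints on the empirical likelihood weights of the labeled data. The likelihood then finds the best combination of the two sources without an explicit tuning step, and its weights form a calibrated distribution that serves all functionals. Their labels are missing completely at random, in a single pattern. We treat the complete cases as the labeled sample and \textit{each incomplete pattern as a separate unlabeled sample}. The constraints then do two jobs: they identify the unknown mechanism, and they carry out the projection that defines the efficient influence function.

Write $k=\max_{r\in\cR}|r|$. Our results are the following.
\begin{itemize}
\item \textbf{Efficient inference for arbitrary patterns.} If the $\pi_r$ are H\"older smooth of order $\alpha>k/2$, one set of positive weights on the complete cases is efficient for every $Pf$ with $f\in L^2$ (Theorem~\ref{thm:main}). Neither the density of $X$ nor $f$ needs any smoothness, and the probabilities of incomplete patterns may vanish.
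\item \textbf{The smoothness threshold.} For every family of patterns, the root-$n$ rate is unattainable when $\alpha<k/2$ (Theorem~\ref{thm:lower}). Nonmonotone missingness thus requires no more smoothness than its largest incomplete pattern would require alone.
\item \textbf{Distribution learning and confidence regions.} The weighted distribution function converges weakly to the efficient Gaussian process (Theorem~\ref{thm:dist}). An empirical likelihood ratio has a chi-squared limit, so no variance needs to be estimated (Theorem~\ref{thm:LR}).
\end{itemize}

\subsection{Related work}

\citet{RRZ1994} characterized the influence functions under MAR and constructed locally efficient estimators when the mechanism is known or correctly parametrized; see also \citet{Tsiatis2006}. \citet{RobinsGill1997} showed how difficult nonmonotone MAR mechanisms are to model. The closest method to ours is that of \citet{SunTchetgen2018}, who fit a parametric model for each $\pi_r$ and weight the complete cases by the inverse of $1-\sum_r\pi_r$. Our weights start from the same form.

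Nonparametric efficiency is known when the mechanism depends only on variables that are always observed \citep{ChaudhuriGuilkey2016}, when data are missing completely at random \citep{Berrett2024}, and in particular coarsening models such as bivariate censoring \citep{vdL1996}. Under general MAR, \citet{CheriefNaf2026} obtained nonparametric rates for estimating a smooth density. We know of no earlier root-$n$ result for model \eqref{eq:mar} with arbitrary patterns, a nonparametric mechanism and a nonsmooth data law.

With a single incomplete pattern, much more is known. Sieve and calibration weights are efficient under strong smoothness \citep{HIR2003,ChanYamZhang2016}, and empirical likelihood has been used to combine estimating equations \citep{QinZhangLeung2009}. The minimal smoothness was found through higher-order influence functions \citep{Robins2008,Robins2009}. \citet{LMNR2017} attained it without smoothness of the covariate density; see also \citet{NeweyRobins2018}. Those constructions use an explicit first-order influence function, which is unavailable here. We borrow from them the principle that independent observations should be used to remove the bias of inverting a large Gram matrix. Our lower bound is a version of the construction of \citet{Robins2009}.

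The recursion in Section~\ref{sec:seq} is linear stochastic approximation \citep{PolyakJuditsky1992}. Recursions of this kind have been used to compute Newton steps \citep{ABH2017}, and online one-step estimators were studied by \citet{vdLLendle2014}. Our confidence regions use the blocking device of \citet{Kitamura1997}.

\subsection{Organization}

Section~\ref{sec:method} describes the model, constructs the weights and states the upper and lower bounds. Section~\ref{sec:ext} treats distribution functions and confidence regions, and Section~\ref{sec:con} discusses limitations. All proofs are in the supplementary material.

\textbf{Notation.} Let $M=|\cR|$, and assume $k\geq1$. An \textit{array} is a family $u=(u_r)_{r\in\cR}$ in which $u_r$ is a function of $x_r$. We write $u(x)\in\bR^M$ for its value and $u_+=\sum_ru_r$. Products and quotients of arrays are componentwise. The Euclidean norm is $|\cdot|$ and the indicator function is $I(\cdot)$. We put $\langle u,v\rangle=\int u(x)^\T v(x)\,dx$. The norms $\|\cdot\|$ and $\|\cdot\|_\nu$ are those of $L^2$ and $L^\nu$ for Lebesgue measure on $[0,1]^d$, and $\|\cdot\|_\infty$ is the supremum norm. The H\"older norm $\|\cdot\|_{C^\alpha}$ bounds all derivatives of order less than $\alpha$, together with the H\"older constants of exponent $\alpha-\lceil\alpha\rceil+1$ of the highest ones. Constants $c,C>0$ depend only on $(d,\cR,\alpha,B,\epsilon)$ below, and on the order of a moment when one appears.

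\section{Empirical likelihood for nonmonotone missing data}\label{sec:method}

\subsection{The model and its efficiency bound}

Fix $\alpha>0$, $B\geq1$ and $\epsilon\in(0,1)$. For an array $a$, put $a_0=1-a_+$, and let
\[
\cA=\big\{a:\ \|a_r\|_{C^\alpha}\leq B\text{ and }a_r\geq0\text{ for all }r\in\cR,\quad a_0\geq\epsilon\text{ on }[0,1]^d\big\}.
\]

\begin{asmp}\label{asmp:model}
(a) Condition \eqref{eq:mar} holds with $\pi\in\cA$. (b) The law $P$ has a density with values in $[1/B,B]$.
\end{asmp}

Let $\cM$ be the set of all such pairs $(P,\pi)$. The family $\cR$ is arbitrary and may contain the empty pattern. The procedure uses $\alpha$, $B$ and $\epsilon$, for which any valid bounds suffice.

\begin{exmp}\label{exmp:ppi}
If $\cR=\{r\}$ and $\pi_r$ is constant, the data consist of a labeled and an unlabeled sample, as in semi-supervised and prediction-powered inference.
\end{exmp}

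\begin{exmp}\label{exmp:two}
If $d=2$ and $\cR=\{\{1\},\{2\}\}$, each variable may be missing with a probability that depends on the other. Here $k=1$, so our results cover all Lipschitz mechanisms with $\pi_0$ bounded below.
\end{exmp}

The next proposition is due to \citet{RRZ1994}. We include its short proof in the supplement.

\begin{prop}\label{prop:eif}
Under Assumption~\ref{asmp:model}, for each $f\in L^2$ the equation
\begin{equation}\label{eq:int}
\pi_0(X)f^*(X)+\sum_{r\in\cR}\pi_r(X_r)\,\E\{f^*(X)\mid X_r\}=f(X)
\end{equation}
has a unique solution $f^*\in L^2$, and $\|f^*\|\leq C\|f\|$. Whether or not $\pi$ is known, the efficient influence function for $Pf$ with $P$ nonparametric is
\[
\varphi_f(O)=\Delta f^*(X)+\sum_{r\in\cR}I(R=r)\,\E\{f^*(X)\mid X_r\}-Pf .
\]
\end{prop}

\subsection{An empirical likelihood perspective}

Let $w_i$ be probability weights on the complete cases. In Example~\ref{exmp:ppi}, \citet{WWZ2025} require the weighted mean of an auxiliary function $h_r(X_r)$ to equal its mean over the pooled sample. Under \eqref{eq:mar} a pooled mean is not available. What pattern $r$ does supply is an unbiased estimate of $P(\pi_rh_r)$. Given a working mechanism $a$ and a linear space $\cH$ of arrays, we therefore consider
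\begin{equation}\label{eq:EL}
\max\Big\{\prod_{\Delta_i=1}w_i:\ w_i\geq0,\ \sum_{\Delta_i=1}w_i=1,\ 
\sum_{\Delta_i=1}w_i\sum_{r}(a_rh_r)(X_{i,r})=\frac1n\sum_{\Delta_i=0}h_{R_i}(X_{i,R_i})\ \ \forall h\in\cH\Big\}.
\end{equation}
Define the \textit{auxiliary contrast}
\[
\psi(O;a,h)=\sum_{r\in\cR}\Big\{I(R=r)-\Delta\frac{a_r(X_r)}{a_0(X)}\Big\}h_r(X_r).
\]
It is observable, and it has mean zero when $a=\pi$. Suppose that $\cH$ contains the constant arrays and that $a$ solves
\begin{equation}\label{eq:ELeq}
\sum_{i=1}^n\psi(O_i;a,h)=0\qquad\text{for all }h\in\cH .
\end{equation}
Then $w_i=1/\{na_0(X_i)\}$ is feasible in \eqref{eq:EL}; the choice $h\equiv1$ shows that these weights sum to one. They also satisfy the Lagrange condition, because $1/w_i=n\{1-\sum_ra_r(X_{i,r})\}$ is a linear combination of the constraint functions. So a solution of \eqref{eq:ELeq} is a mechanism whose inverse probability weights are exactly the empirical likelihood weights. No target $f$ appears in these equations.

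To explain why the weights should be efficient, put $h_r^*=\E(f^*\mid X_r)$. Equation \eqref{eq:int} gives
\begin{equation}\label{eq:aipw}
\varphi_f(O)+Pf=\Delta f(X)/\pi_0(X)+\psi(O;\pi,h^*).
\end{equation}
The efficient estimator thus differs from a weighted mean only by an auxiliary contrast. Weights that make all contrasts vanish make this correction automatically.

The difficulty is quantitative. To approximate $\pi$ within $o(n^{-1/2})$, the dimension of $\cH$ must exceed $n^{k/(2\alpha)}$, which is almost $n$ near the threshold. Solving that many nonlinear equations on the sample being weighted creates a bias. We therefore solve \eqref{eq:ELeq} in two stages.

\subsection{Constructing the weights}

Let $V_N$ be the space of arrays whose $r$th component is a polynomial of degree less than $\alpha$ on each cell of the grid of side $1/N$ on $[0,1]^r$. Let $\Pi_N$ be the orthogonal projection onto $V_N$. Assume $\alpha>k/2$, and set
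\[
n_0=\lfloor n/\log n\rfloor,\qquad N_0=\lceil n^{1/(2\alpha+k)}\rceil,\qquad N_1=N_0^2,\qquad \eta=(\log n)^3/n,\qquad\tau=\epsilon/M .
\]

\subsubsection{A pilot mechanism from coarse constraints}

Take a pattern $r$, a cell $Q\subseteq[0,1]^r$ of the $N_0$-grid with lower corner $z$, and a multi-index $\beta$ of order less than $\alpha$. Form the array whose $r$th component is
\[
\vol(Q)^{-1}\{N_0(x_r-z)\}^\beta I(x_r\in Q)
\]
and whose other components are zero. These arrays make up a basis $\cT$ of $V_{N_0}$. Using only the first $n_0$ observations, choose
\begin{equation}\label{eq:pilot}
a\in\underset{a'\in\cA}{\arg\min}\ \max_{h\in\cT}\Big|\frac1{n_0}\sum_{i=1}^{n_0}\psi(O_i;a',h)\Big| .
\end{equation}
The set $\cA$ is compact in the supremum norm and the criterion is continuous, so a measurable minimizer exists.

\begin{prop}\label{prop:pilot}
Let $\rho_n=n^{-\alpha/(2\alpha+k)}\log n$. Under Assumption~\ref{asmp:model} with $\alpha>k/2$, we have $\|a-\pi\|_\infty\leq C\rho_n$ with probability at least $1-C/n$.
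\end{prop}

The supremum norm matters here. The second-order error of our estimator pairs $(a-\pi)^2$ with a function that is only known to be square-integrable.

\subsubsection{Sequential calibration to fine constraints}\label{sec:seq}

For arrays $u$ and $v$, define
\[
s(O;a,v)=\psi\Big(O;a,\frac v{a+\tau}\Big),\qquad
q_a(u,v)=\sum_{r}\frac{u_rv_r}{a_r+\tau}+\frac{u_+}{a_0}\sum_r\frac{a_rv_r}{a_r+\tau}.
\]
With $\tau=0$, $s$ would be the score of the mechanism in direction $v$. The positive constant $\tau$ allows pattern probabilities to vanish. Replacing $a$ by $a+u$ in the contrast, with the auxiliary function held fixed, changes $s$ to first order by $-\Delta q_a(u,v)/a_0$.

Let $V=V_{N_1}$. Define $S_t\in V$ and a linear map $J_t:V\to V$ by
\[
\langle S_t,v\rangle=s(O_t;a,v),\qquad
\langle J_tu,v\rangle=\frac{\Delta_t}{a_0(X_t)}\,q_a(u,v)(X_t)\qquad(u,v\in V).
\]
The linearized form of \eqref{eq:ELeq} is $\sum_t(S_t-J_tu)=0$. We enforce it in a single pass through the remaining data:
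\begin{equation}\label{eq:rec}
u_{n_0+1}=0,\qquad u_{t+1}=u_t+\eta\,(S_t-J_tu_t)\qquad(n_0<t\leq n).
\end{equation}
After $n_0$ steps of burn-in, each unit receives the linearized empirical likelihood weight that is current when it arrives:
\begin{equation}\label{eq:weights}
W_t=\frac{\Delta_t}{a_0(X_t)}\Big\{1+\frac{u_{t,+}(X_t)}{a_0(X_t)}\Big\},\qquad
\hat Pf=\frac{\sum_{t>2n_0}W_tf(X_t)}{\sum_{t>2n_0}W_t}.
\end{equation}
If some weight is negative or all are zero, let $\hat P$ be the uniform distribution.

\begin{thm}\label{thm:main}
Suppose that Assumption~\ref{asmp:model} holds with $\alpha>k/2$.
\begin{enumerate}
\item[(a)] Uniformly over $\cM$, $\max_{t>2n_0}|\pi_0(X_t)W_t-\Delta_t|\to0$ in probability. In particular, with probability tending to one, every complete case with $t>2n_0$ has positive weight.
\item[(b)] For every $f\in L^2$,
\[
\sqrt n\,(\hat Pf-Pf)=\frac1{\sqrt n}\sum_{i=1}^n\varphi_f(O_i)+o_P(1)\rightsquigarrow\cN\big(0,\E(\varphi_f^2)\big).
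\]
\item[(c)] For every $x>0$,
\[
\limsup_{n\to\infty}\ \sup_{\cM}\ \sup_{\|f\|\leq1}\Pr\big(\sqrt n\,|\hat Pf-Pf|>x\big)\leq C/x^2 .
\]
\end{enumerate}
\end{thm}

By part (b), the same weights attain the efficiency bound for every $f$. Asymptotically, nothing is lost by not knowing the mechanism.

\begin{remark}[Why the calibration is sequential]
The multiplier $u_t$ depends only on earlier observations, and \eqref{eq:rec} is linear. Hence the mean of $u_t$ follows the population recursion exactly, however large $V$ is. At the same time, the constraints evaluated along the path telescope, so they hold up to a boundary term. These two properties give the proof.
\end{remark}

\begin{remark}[On computation]
One step of \eqref{eq:rec} changes only the polynomials on the cells that contain the current observation. It therefore takes a bounded number of arithmetic operations and evaluations of $a$. We make no claim about the cost of solving \eqref{eq:pilot}. The proof uses the pilot only through the inclusion $a\in\cA$ and the conclusion of Proposition~\ref{prop:pilot}.
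\end{remark}

\subsection{Sharpness of the smoothness condition}

\begin{thm}\label{thm:lower}
Let $\cR$ be any family of patterns, and suppose that $\alpha<k/2$, $B\geq3$ and $\epsilon\leq1/4$. There is a coordinate $j$ such that, with $f(x)=I(x_j\leq1/2)$ and for all large $n$,
\[
\inf_{\hat\theta}\ \sup_{\cM}\ \Pr\big(|\hat\theta-Pf|\geq c\,n^{-2\alpha/(2\alpha+k)}\big)\geq\frac14 ,
\]
where the infimum is over all estimators.
\end{thm}

The exponent $2\alpha/(2\alpha+k)$ is below $1/2$ exactly when $\alpha<k/2$. Together with Theorem~\ref{thm:main}(c), this shows that $k/2$ is the threshold for root-$n$ estimation over $\cM$.

\section{Extensions: distribution learning and confidence regions}\label{sec:ext}

\subsection{Distribution learning}

Let $f_y(x)=I(x\leq y)$, with the inequality taken coordinatewise. Put $F(y)=Pf_y$ and $\hat F(y)=\hat Pf_y$. Since $\hat P$ is a probability measure, $\hat F$ is a proper distribution function.

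\begin{thm}\label{thm:dist}
Under the conditions of Theorem~\ref{thm:main}, $\sqrt n(\hat F-F)$ converges weakly in $\ell^\infty([0,1]^d)$ to a tight centered Gaussian process with covariance $\E(\varphi_{f_y}\varphi_{f_{y'}})$.
\end{thm}

\subsection{Empirical likelihood ratio confidence regions}

Let $\theta^*$ satisfy $Pg_{\theta^*}=0$, where $g_\theta$ takes values in $\bR^p$. Put $L=\lfloor\log n\rfloor$ and $m=\lfloor(n-2n_0)/L\rfloor$. Let $I_1,\ldots,I_L$ be consecutive blocks of $m$ indices, starting at $2n_0+1$. Define $Z_b(\theta)=m^{-1/2}\sum_{t\in I_b}W_tg_\theta(X_t)$ and
\[
T_n(\theta)=-2\max\Big\{\sum_{b=1}^L\log(L\omega_b):\ \omega_b\geq0,\ \sum_b\omega_b=1,\ \sum_b\omega_bZ_b(\theta)=0\Big\},
\]
with $T_n(\theta)=\infty$ if the constraints are infeasible.

\begin{thm}\label{thm:LR}
Under the conditions of Theorem~\ref{thm:main}, if $g_{\theta^*}(X)$ has a finite, positive definite covariance matrix, then $T_n(\theta^*)\rightsquigarrow\chi^2_p$.
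\end{thm}

Thus $\{\theta:T_n(\theta)\leq\chi^2_{p,1-\gamma}\}$ has asymptotic coverage $1-\gamma$. No smoothness in $\theta$ is required, so quantiles are covered. Neither \eqref{eq:int} nor the efficient variance has to be estimated.

\section{Concluding remarks}\label{sec:con}

Under MAR with arbitrary patterns, efficient nonparametric inference is possible when the mechanism has more than $k/2$ derivatives, and root-$n$ inference is impossible when it has fewer. The estimator is a weighting of the complete cases, obtained by treating the incomplete cases as auxiliary moment constraints.

Our results have several limits. They do not cover the boundary case $\alpha=k/2$, and we do not claim that the rate in Theorem~\ref{thm:lower} is attainable. The threshold is sharp when the data law has no smoothness; with a smooth density a lower threshold may be possible, as it is for a single pattern. We use the two-sided bound on the density throughout. Finally, the theory is asymptotic, the tuning constants were chosen to keep the proofs short, and we report no numerical experiments.

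\newpage
\begin{center}
{\Large\bf Supplementary Material}
\end{center}

\setcounter{section}{0}\setcounter{equation}{0}\setcounter{thm}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\renewcommand{\theequation}{S.\arabic{equation}}
\renewcommand{\thethm}{S.\arabic{thm}}

Section~\ref{supp:theory} states a general expansion from which Theorems~\ref{thm:main}, \ref{thm:dist} and \ref{thm:LR} follow. Section~\ref{supp:proof} contains the proofs.

\section{General theory of the calibrated weights}\label{supp:theory}

For $\alpha>k/2$, put $\kappa=(2\alpha-k)/(2\alpha+k)\in(0,1)$, $K=N_1^k$ and $\Pi=\Pi_{N_1}$. Then
\begin{equation}\label{eq:rates}
K\asymp n^{1-\kappa},\qquad \rho_n^2=n^{-(1+\kappa)/2}(\log n)^2,\qquad N_1^{-\alpha}\leq\rho_n^2,\qquad \eta K\to0 .
\end{equation}
For $f\in L^2$, let $v^*=(\pi+\tau)h^*$, where $h_r^*=\E(f^*\mid X_r)$. Thus $\|v^*\|\leq C\|f\|$. For a random variable or vector $Z$, write $[Z]_\nu=(\E|Z|^\nu)^{1/\nu}$.

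\begin{thm}\label{thm:general}
Suppose that Assumption~\ref{asmp:model} holds with $\alpha>k/2$. Condition on the first $n_0$ observations, and assume that $\|a-\pi\|_\infty\leq C\rho_n$. Fix $\nu\geq2$. For all large $n$, uniformly over $\cM$, the following hold for every interval of indices $I\subseteq(2n_0,n]$ with $|I|\geq n/(2\log n)$ and every $f\in L^2$:
\begin{align}
\Big[|I|^{-1/2}\sum_{t\in I}\{W_tf(X_t)-Pf-\varphi_f(O_t)\}\Big]_2
&\leq C\Big(\|v^*-\Pi v^*\|+\frac{\|f\|}{\log n}\Big),\label{eq:genA}\\
\Big[n^{-1/2}\sum_{t\in I}\{W_tf(X_t)-Pf\}\Big]_\nu
&\leq C\big(\|f\|+n^{1/\nu-1/2}\|f\|_\nu\big).\label{eq:genB}
\end{align}
\end{thm}

\section{Proofs}\label{supp:proof}

Write $\delta=\pi-a$, so that $\pi_0=a_0-\delta_+$. Conditioning on $X$ gives, for $a\in\cA$,
\begin{equation}\label{eq:meanpsi}
\E\,\psi(O;a,h)=\E\Big(\sum_r\delta_rh_r+\frac{\delta_+}{a_0}\sum_ra_rh_r\Big),
\qquad\text{hence}\qquad \E\,s(O;a,v)=\E\,q_a(\delta,v).
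\end{equation}
Pointwise in $x$,
\begin{equation}\label{eq:coercive}
|q_a(u,v)|\leq C|u||v|,\qquad q_a(u,u)\geq\tfrac34|u|^2 .
\end{equation}
For the second inequality, put $A=\sum_ru_r^2/(a_r+\tau)$ and $z=\sum_r\tau u_r/(a_r+\tau)$. Cauchy--Schwarz gives $z^2\leq M\tau A=\epsilon A$. Therefore
\[
q_a(u,u)=A+\frac{u_+^2-u_+z}{a_0}\geq A-\frac{z^2}{4\epsilon}\geq\frac34A .
\]
Finally $A\geq|u|^2$, because $a_r+\tau\leq1-\epsilon+\tau\leq1$.

Taylor's theorem and the equivalence of norms for polynomials on a cell give
\begin{equation}\label{eq:sieve}
\|u-\Pi_Nu\|_\infty\leq CN^{-\alpha}\max_r\|u_r\|_{C^\alpha},\qquad
\|v\|_\infty\leq CN^{k/2}\|v\|\quad(v\in V_N).
\end{equation}
Also, $\|u-\Pi_Nu\|\to0$ as $N\to\infty$ for every square-integrable array $u$.

\subsection*{The efficient influence function (Proposition~\ref{prop:eif})}

The left side of \eqref{eq:int} defines a bounded self-adjoint operator on $L^2(P)$. Its quadratic form at $b$ is
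\[
\E(\pi_0b^2)+\sum_r\E\{\pi_r\E(b\mid X_r)^2\}\geq\epsilon\,\E(b^2),
\]
so it has a bounded inverse. By \eqref{eq:int}, $\E(\varphi_f\mid X)=f-Pf$. By \eqref{eq:mar}, $\varphi_f=\E(f^*-Pf\mid O)$, and hence $Pf^*=Pf$.

For bounded $b$ with $Pb=0$, the submodel $(1+tb)\,dP$ with $\pi$ fixed has score $\E(b\mid O)$, and
\[
\E\{\varphi_f\E(b\mid O)\}=\E(\varphi_fb)=P(fb).
\]
This is the derivative of the target, so $\varphi_f$ is a gradient. It lies in the closure of the set of these scores, so it is the efficient one. A perturbation $\pi+tu$ of the mechanism has score $u_r/\pi_r$ on $\{R=r\}$ and $-u_+/\pi_0$ on $\{\Delta=1\}$. The covariance of this score with $\varphi_f$ is $\sum_r\E\{u_r(h_r^*-f^*)\}=0$. Thus $\varphi_f$ remains a gradient when $\pi$ is unknown. \qed

\medskip
We record one consequence of \eqref{eq:int}. For every square-integrable array $u$,
\begin{equation}\label{eq:dualstar}
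\E\,q_\pi(u,v^*)=\E\Big\{u_+f^*+\frac{u_+}{\pi_0}(f-\pi_0f^*)\Big\}=\E(u_+f/\pi_0).
\end{equation}

\subsection*{Uniform accuracy of the pilot (Proposition~\ref{prop:pilot})}

\noindent\textbf{Fact I:} With probability at least $1-C/n$,
\[
\zeta:=\max_{h\in\cT}|\E\,\psi(O;a,h)|\leq C\rho_n ,
\]
where the expectation is over a new observation $O$.

\medskip
\noindent\textit{Proof of Fact I.} We use three standard results.
\begin{enumerate}
\item[(i)] The logarithm of the covering number of $\cA$ at radius $x\leq1$ in the supremum norm is at most $Cx^{-k/\alpha}$ \citep[Theorem 2.7.1]{vdVW1996}.
\item[(ii)] Let $Z$ be the supremum of $|\text{sample mean}-\text{mean}|$ over a class with envelope $H$, based on $n_0$ observations. Then $\E Z$ is at most a constant times $n_0^{-1/2}(\E H^2)^{1/2}$ times the bracketing entropy integral of the class \citep[Theorem 2.14.2]{vdVW1996}.
\item[(iii)] With probability at least $1-e^{-x}$, we have $Z\leq2\E Z+C(x\,\E H^2/n_0)^{1/2}+Cx\|H\|_\infty/n_0$ \citep{Bousquet2002}.
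\end{enumerate}
Fix $h\in\cT$. The class $\{\psi(\cdot\,;a',h):a'\in\cA\}$ has envelope $H=C|h(X)|$, with $\|H\|_\infty\leq CN_0^k$ and $\E H^2\leq CN_0^k$. Two of its members differ by at most $H\|a'-a''\|_\infty$. By (i) and $\alpha>k/2$, its bracketing entropy integral is bounded by a constant.

Apply (ii) and (iii) with $x=2\log n$, and note that $N_0^k(\log n)/n_0\leq C\rho_n^2$ and $|\cT|\leq Cn$. With probability at least $1-C/n$, the sample means in \eqref{eq:pilot} are within $C\rho_n$ of their expectations, for all $a'\in\cA$ and all $h\in\cT$. The expectations vanish at $a'=\pi$, so the minimum in \eqref{eq:pilot} is at most $C\rho_n$. Fact I follows. \qed

\medskip
The rest of the proof is deterministic. Expanding in the basis $\cT$, cell by cell, gives
\begin{equation}\label{eq:l1test}
|\E\,\psi(O;a,h)|\leq C\zeta\|h\|_1\qquad(h\in V_{N_0}).
\end{equation}
We localize one coordinate at a time. For $T\subseteq\{1,\ldots,d\}$ and a cell $Q$ of the $N_0$-grid on $[0,1]^T$, put
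\[
\|u\|_Q^2=\vol(Q)^{-1}\int I(x_T\in Q)\,|u(x)|^2\,dx .
\]
For $T=\emptyset$ this is $\|u\|^2$. Let $D_j$ be the maximum of $\|\delta\|_Q$ over all $|T|\leq j$ and all cells $Q$, and let $D_{-1}=0$.

Fix $T$ with $|T|=j$ and a cell $Q$, and write $\chi=I(x_T\in Q)$. Split $\delta=\delta'+\delta''$, where $\delta'$ keeps the components with $r\supseteq T$. If $r\not\supseteq T$, then the restriction $x_T\in Q$ constrains at most $j-1$ of the arguments of $\delta_r$. Since Lebesgue measure is a product measure,
\[
\|\delta''\|_Q\leq\sqrt M\,D_{j-1}.
\]

Let $h=\chi\,\Pi_{N_0}\{\delta'/(a+\tau)\}$. For $r\supseteq T$, the function $\chi$ is the indicator of a union of cells of $[0,1]^r$. Hence $h\in V_{N_0}$, and $\|h\|_1\leq C\vol(Q)\|\delta'\|_Q$ because the projection acts cell by cell. The components of $\delta'/(a+\tau)$ have $C^\alpha$ norm at most $C$. By \eqref{eq:meanpsi}, \eqref{eq:sieve} and \eqref{eq:l1test},
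\[
|\E\{\chi q_a(\delta,\delta')\}|
\leq|\E\,\psi(O;a,h)|+CN_0^{-\alpha}\,\E(\chi|\delta|)
\leq C\vol(Q)\big(\zeta\|\delta'\|_Q+N_0^{-\alpha}\|\delta\|_Q\big).
\]
On the other hand, \eqref{eq:coercive} and the bounds on the density give
\[
\E\{\chi q_a(\delta,\delta')\}\geq\vol(Q)\big(c\|\delta'\|_Q^2-C\|\delta''\|_Q\|\delta'\|_Q\big).
\]
Combining the two bounds,
\[
\|\delta'\|_Q^2\leq C(\zeta+N_0^{-\alpha}+D_{j-1})\|\delta'\|_Q+CN_0^{-\alpha}D_{j-1}.
\]
Therefore $D_j\leq C(\zeta+N_0^{-\alpha}+D_{j-1})$, and induction on $j$ gives $D_k\leq C\rho_n$.

On each cell $Q$ of $[0,1]^r$, the function $\delta_r$ is within $CN_0^{-\alpha}$ of a polynomial of degree less than $\alpha$. Hence $\sup_Q|\delta_r|\leq C(\|\delta\|_Q+N_0^{-\alpha})\leq C\rho_n$. \qed

\subsection*{Expansion of the weighted means (Theorem~\ref{thm:general})}

All expectations here are conditional on the pilot, so $a$ is nonrandom. Let $\cF_t$ be generated by the first $t$ pairs $(X_i,R_i)$. Then $u_t$ is $\cF_{t-1}$-measurable.

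For martingale differences $d_j$ and $\nu\geq2$, Rosenthal's inequality \citep[Theorem 2.12]{HallHeyde1980} states that
\[
\E\Big|\sum_jd_j\Big|^\nu\leq C\,\E\Big\{\sum_j\E(d_j^2\mid\cF_{j-1})\Big\}^{\nu/2}+C\sum_j\E|d_j|^\nu .
\]
We use it in the following form. Suppose that
\[
\E(|d_j|^\mu\mid\cF_{j-1})\leq C\int U_j(x)^\mu|y_j(x)|^\mu\,dx\qquad(\mu=2,\nu),
\]
where $y_j$ is nonrandom and $U_j\geq0$ satisfies $\sup_x[U_j(x)]_\nu\leq b_j$. Then Minkowski's integral inequality gives
\begin{equation}\label{eq:rosenthal}
\Big[\sum_jd_j\Big]_\nu\leq C\Big(\sum_jb_j^2\|y_j\|^2\Big)^{1/2}+C\Big(\sum_jb_j^\nu\|y_j\|_\nu^\nu\Big)^{1/\nu}.
\end{equation}
Note also that, by \eqref{eq:sieve},
\begin{equation}\label{eq:nikolskii}
\|v\|_\nu\leq CK^{1/2-1/\nu}\|v\|\qquad(v\in V).
\end{equation}

Let $S=\E S_t$ and $J=\E J_t$, so that $\langle Ju,v\rangle=\E\{(\pi_0/a_0)q_a(u,v)\}$. By \eqref{eq:coercive}, $\|J\|\leq C$ and $\langle Ju,u\rangle\geq2c_1\|u\|^2$ for a constant $c_1>0$. Thus $J$ is invertible with $\|J^{-1}\|\leq C$. For large $n$, the operator $A=\mathrm{Id}-\eta J$ satisfies
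\[
\|A\|^2\leq1-4c_1\eta+C\eta^2\leq e^{-2c_1\eta}.
\]
Put $u^\circ=J^{-1}S$.

\medskip
\noindent\textbf{Fact II:} $\|u^\circ-\delta\|\leq C\rho_n^2$ and $\|u^\circ\|_\infty\leq Cn^{-\kappa/3}$.

\medskip
\noindent\textit{Proof of Fact II.} For $v\in V$, \eqref{eq:meanpsi} gives
\[
\langle S-J\Pi\delta,v\rangle=\E\Big\{\frac{\delta_+}{a_0}q_a(\delta,v)\Big\}+\E\Big\{\frac{\pi_0}{a_0}q_a(\delta-\Pi\delta,v)\Big\}.
\]
We have $\|\delta\|_\infty\leq C\rho_n$ and $\|\delta-\Pi\delta\|_\infty\leq CN_1^{-\alpha}\leq C\rho_n^2$. So the right side is at most $C\rho_n^2\|v\|$ in absolute value, and $\|u^\circ-\Pi\delta\|\leq C\rho_n^2$. This proves the first claim. By \eqref{eq:sieve}, $\|u^\circ\|_\infty\leq C(\rho_n+\sqrt K\rho_n^2)$, and the second claim follows from \eqref{eq:rates}. \qed

\medskip
\noindent\textbf{Fact III:} For $2n_0<t\leq n+1$ and $v\in V$,
\[
[\langle u_t-u^\circ,v\rangle]_\nu\leq C\sqrt\eta\,\|v\|,\qquad \sup_x[u_t(x)]_\nu\leq Cn^{-\kappa/3}.
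\]

\noindent\textit{Proof of Fact III.} Let $\xi_j=(S_j-J_ju_j)-(S-Ju_j)$, a martingale difference. Then \eqref{eq:rec} gives
\[
u_t-u^\circ=-A^{t-n_0-1}u^\circ+\eta\sum_{j=n_0+1}^{t-1}A^{t-1-j}\xi_j .
\]
Since $|\langle S_j-J_ju_j,v\rangle|\leq C\{1+|u_j(X_j)|\}\,|v(X_j)|$, we have
\[
\E(|\langle\xi_j,v\rangle|^\mu\mid\cF_{j-1})\leq C\int\{1+|u_j(x)|\}^\mu|v(x)|^\mu\,dx\qquad(\mu=2,\nu).
\]
Put
\[
b_j=1+\sup_x[u_j(x)]_\nu,\qquad \Gamma_j=1+\sqrt K\,e^{-c_1\eta(j-n_0)/2}.
\]
We prove by induction that $b_j\leq2\Gamma_j$. This holds for $j=n_0+1$. Assume it for all $j<t$.

Let $y_j=(A^*)^{t-1-j}v$, where $A^*$ is the adjoint. Since $\Gamma_j\leq\Gamma_te^{c_1\eta(t-j)/2}$,
\[
b_j\|y_j\|\leq C\,\Gamma_t\,e^{-c_1\eta(t-j)/2}\|v\| .
\]
Apply \eqref{eq:rosenthal} and \eqref{eq:nikolskii}, and sum the geometric series. This gives
\[
\Big[\eta\sum_j\langle\xi_j,y_j\rangle\Big]_\nu
\leq C\,\Gamma_t\big(\eta^{1/2}+\eta^{1-1/\nu}K^{1/2-1/\nu}\big)\|v\|
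\leq C\,\Gamma_t\sqrt\eta\,\|v\|,
\]
where the last step uses $\eta K\leq1$. As $\|u^\circ\|\leq C\rho_n$, it follows that
\begin{equation}\label{eq:linfun}
[\langle u_t-u^\circ,v\rangle]_\nu\leq C\big(\rho_ne^{-c_1\eta(t-n_0)}+\Gamma_t\sqrt\eta\big)\|v\| .
\end{equation}
By \eqref{eq:sieve}, evaluation of a component at a point is a linear functional on $V$ of norm at most $C\sqrt K$. Hence
\begin{equation}\label{eq:pointwise}
\sup_x[u_t(x)]_\nu\leq\|u^\circ\|_\infty+C\big(\rho_n+\sqrt{\eta K}\big)\Gamma_t .
\end{equation}
The constants do not depend on $t$. For large $n$ the right side is at most $\Gamma_t$, which closes the induction.

For $t>2n_0$ we have $\eta(t-n_0)\geq(\log n)^2/2$. So the exponential terms are smaller than every negative power of $n$, and $\Gamma_t\leq2$. Fact III now follows from \eqref{eq:linfun}, \eqref{eq:pointwise}, Fact II and \eqref{eq:rates}. \qed

\medskip
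Fix $f\in L^2$. For square-integrable arrays $u$, define
\[
\ell(u)=\E\big(\pi_0fu_+/a_0^2\big),
\]
so that $|\ell(u)|\leq C\|f\|\|u\|$. Let $v_n\in V$ be the solution of
\begin{equation}\label{eq:galerkin}
\langle Ju,v_n\rangle=\ell(u)\qquad\text{for all }u\in V .
\end{equation}
Then $\|v_n\|\leq C\|f\|$. This array is used only in the analysis. Put
\[
Y_t=\Delta_tf(X_t)/a_0(X_t)+s(O_t;a,v_n).
\]

\noindent\textbf{Fact IV:} $|\E Y_t-Pf|\leq C\rho_n^2\|f\|$ and
\[
[Y_t-Pf-\varphi_f(O_t)]_2\leq C\big(\rho_n\|f\|+\|v^*-\Pi v^*\|\big).
\]

\noindent\textit{Proof of Fact IV.} By \eqref{eq:galerkin}, $\langle S,v_n\rangle=\langle Ju^\circ,v_n\rangle=\ell(u^\circ)$. Using $\pi_0=a_0-\delta_+$ twice,
\[
\E Y_t-Pf=-\E(\delta_+f/a_0)+\ell(u^\circ)=-\E(\delta_+^2f/a_0^2)+\ell(u^\circ-\delta).
\]
Both terms are at most $C\rho_n^2\|f\|$ in absolute value, the second by Fact II.

For $u\in V$, equations \eqref{eq:galerkin} and \eqref{eq:dualstar} give
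\[
\langle Ju,v_n-\Pi v^*\rangle
=\big\{\ell(u)-\E(u_+f/\pi_0)\big\}
+\E\Big\{q_\pi(u,v^*)-\frac{\pi_0}{a_0}q_a(u,\Pi v^*)\Big\}.
\]
The coefficients of $q_a$ are Lipschitz functions of $a$. So the right side is at most $C\|u\|(\rho_n\|f\|+\|v^*-\Pi v^*\|)$. Taking $u=v_n-\Pi v^*$ and using coercivity,
\[
\|v_n-v^*\|\leq C\big(\rho_n\|f\|+\|v^*-\Pi v^*\|\big).
\]
By \eqref{eq:aipw}, $Pf+\varphi_f=\Delta f/\pi_0+s(O;\pi,v^*)$. Comparing this with $Y_t$ proves the second claim. \qed

\medskip
Let $I=\{t_1,\ldots,t_2\}$. Summing \eqref{eq:rec} over $I$ gives
\[
\sum_{t\in I}\langle S_t-J_tu_t,v_n\rangle=\eta^{-1}\langle u_{t_2+1}-u_{t_1},v_n\rangle .
\]
Together with \eqref{eq:weights}, this yields the exact identity
\begin{equation}\label{eq:identity}
\sum_{t\in I}W_tf(X_t)=\sum_{t\in I}Y_t+\sum_{t\in I}e_t-\eta^{-1}\langle u_{t_2+1}-u_{t_1},v_n\rangle,
\end{equation}
where
\[
e_t=\frac{\Delta_tf(X_t)\,u_{t,+}(X_t)}{a_0(X_t)^2}-\langle J_tu_t,v_n\rangle .
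\]
We bound the three terms of \eqref{eq:identity}, starting from the right.

By Fact III, the boundary term has $[\,\cdot\,]_\nu$ at most $C\eta^{-1/2}\|f\|$. This is at most $C|I|^{1/2}\|f\|/\log n$, since $\eta|I|\geq(\log n)^2/2$.

By \eqref{eq:galerkin}, $\E(e_t\mid\cF_{t-1})=\ell(u_t)-\langle Ju_t,v_n\rangle=0$. Moreover, $|e_t|\leq C|u_t(X_t)|\,(|f|+|v_n|)(X_t)$. Hence \eqref{eq:rosenthal}, \eqref{eq:nikolskii} and Fact III give
\[
\Big[\sum_{t\in I}e_t\Big]_\nu\leq Cn^{-\kappa/3}\Big\{|I|^{1/2}\|f\|+|I|^{1/\nu}\big(\|f\|_\nu+K^{1/2-1/\nu}\|f\|\big)\Big\}.
\]

The $Y_t$ are independent and identically distributed. By Fact IV,
\[
\Big[\sum_{t\in I}\{Y_t-Pf-\varphi_f(O_t)\}\Big]_2
\leq C|I|^{1/2}\big(\rho_n\|f\|+\|v^*-\Pi v^*\|\big)+C|I|\rho_n^2\|f\| .
\]
Since $\sqrt n\rho_n^2=n^{-\kappa/2}(\log n)^2$, these three bounds with $\nu=2$ prove \eqref{eq:genA}.

For \eqref{eq:genB}, note that $|Y_t|\leq C(|f|+|v_n|)(X_t)$. Rosenthal's inequality, \eqref{eq:nikolskii} and $K\leq n$ give
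\[
\Big[\sum_{t\in I}(Y_t-\E Y_t)\Big]_\nu\leq C\big(\sqrt n\,\|f\|+n^{1/\nu}\|f\|_\nu\big).
\]
The bias $|I|\,|\E Y_t-Pf|$ and the other two terms of \eqref{eq:identity} obey the same bound. \qed

\subsection*{Positivity and efficiency of the weights (Theorem~\ref{thm:main})}

By Proposition~\ref{prop:pilot}, we may condition on a pilot for which Theorem~\ref{thm:general} applies.

(a) The vector $X_t$ is independent of $u_t$. By Fact III and Markov's inequality,
\[
\Pr\Big\{\max_{t>2n_0}|u_t(X_t)|>n^{-\kappa/6}\Big\}\leq Cn^{1-\nu\kappa/6},
\]
which tends to zero for $\nu>6/\kappa$. Together with $\|a-\pi\|_\infty\leq C\rho_n$, this proves (a).

(b) Put
\[
\mathbb G_nf=n^{-1/2}\sum_{t>2n_0}\{W_tf(X_t)-Pf\}.
\]
For fixed $(P,\pi)$ and $f$ we have $\|v^*-\Pi v^*\|\to0$. Since $n_0=o(n)$, \eqref{eq:genA} gives
\[
\mathbb G_nf=n^{-1/2}\sum_{i=1}^n\varphi_f(O_i)+o_P(1).
\]
For $f\equiv1$ we have $f^*\equiv1$ and $\varphi_f=0$, so $\mathbb G_n1=o_P(1)$ and $n^{-1}\sum_{t>2n_0}W_t\to1$ in probability. With probability tending to one,
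\begin{equation}\label{eq:ratio}
\sqrt n\,(\hat Pf-Pf)=\frac{\mathbb G_nf-(Pf)\,\mathbb G_n1}{n^{-1}\sum_{t>2n_0}W_t}.
\end{equation}
This proves (b).

(c) By \eqref{eq:genB} with $\nu=2$, the numerator of \eqref{eq:ratio} has second moment at most $C\|f\|^2$. By the same bound with $f\equiv1$, the denominator tends to one in probability, uniformly over $\cM$. Chebyshev's inequality proves (c). \qed

\subsection*{The lower bound (Theorem~\ref{thm:lower})}

Choose $r\in\cR$ with $|r|=k$ and a coordinate $j\notin r$. Let $\phi$ be a nonzero smooth function with compact support in $(0,1)^r$ and $|\phi|\leq1$, which changes sign under reflection through the center of the cube. Put $N=\lceil n^{2/(2\alpha+k)}\rceil$. On each cell $Q$ of the $N$-grid on $[0,1]^r$, place a rescaled copy $\phi_Q$ of $\phi$. For signs $\lambda_Q$, let $\xi=\sum_Q\lambda_Q\phi_Q$.

For $\varrho\in\{0,c_0N^{-\alpha}\}$, with $c_0$ a small constant, set
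\[
\pi_r=\frac12-\varrho\xi,\qquad \pi_{r'}=0\quad(r'\neq r),\qquad b=\frac{1/4+\xi/8}{1/2+\varrho\xi}.
\]
Let $X_r$ be uniform. Given $X_r$, let $X_j$ have density $2b$ on $[0,1/2]$ and $2(1-b)$ on $(1/2,1]$. Let the remaining coordinates be uniform and independent of the others. For small $c_0$, all these laws belong to $\cM$. By the symmetry of $\phi$,
\[
Pf=\int b=\int\frac{1/8-\varrho\phi^2/8}{1/4-\varrho^2\phi^2}=\frac12-\frac\varrho2\int\phi^2+O(\varrho^2),
\]
and this value does not depend on the signs. The two choices of $\varrho$ therefore give targets that differ by at least $cN^{-\alpha}$.

Give the signs independent uniform priors, and compare the two resulting mixtures. A sufficient statistic for each unit is $X_r$ together with its category: incomplete, complete with $f=1$, or complete with $f=0$. The conditional probabilities of these categories are
\[
\frac12-\varrho\xi,\qquad\frac14+\frac\xi8,\qquad\frac14-\frac\xi8+\varrho\xi .
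\]
Condition on all the values of $X_r$, which have the same law under both mixtures. The cells are then independent. For a cell with one unit, averaging over the sign gives $(1/2,1/4,1/4)$ under both mixtures. For a cell with $n_Q\geq2$ units, convexity bounds the Kullback--Leibler divergence by $Cn_Qc_0^2N^{-2\alpha}$.

The expected number of units that share their cell with another is at most $n^2N^{-k}$. The total divergence is thus at most $Cc_0^2n^2N^{-2\alpha-k}\leq Cc_0^2$. For small $c_0$, Pinsker's inequality bounds the total variation distance between the mixtures by $1/2$. Hence, under one of the mixtures, any estimator has error at least half the difference of the targets with probability at least $1/4$. \qed

\subsection*{Weak convergence of the distribution function (Theorem~\ref{thm:dist})}

In view of \eqref{eq:ratio}, it suffices to treat $y\mapsto\mathbb G_nf_y$. Its finite-dimensional distributions converge by the proof of Theorem~\ref{thm:main}(b). It remains to prove asymptotic tightness.

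Let $y^{(j)}$ be $y$ rounded down to the grid of side $2^{-j}$. Choose $j_n$ with $2^{j_n}\asymp n^{2/3}$, and fix $\nu>\max(2d,6)$. Let $j\leq j_n$, and let $y,y'$ be points of the level-$j$ grid whose coordinates differ by at most $2^{-j}$. Then $\|f_y-f_{y'}\|\leq C2^{-j/2}$ and $n^{1/\nu-1/2}\leq C2^{-j/2}$. So \eqref{eq:genB} gives
\[
[\mathbb G_n(f_y-f_{y'})]_\nu\leq C2^{-j/2}.
\]
There are at most $C2^{jd}$ such pairs. The maximum $H_j$ of $|\mathbb G_n(f_y-f_{y'})|$ over them therefore satisfies $\E H_j\leq C2^{-j(1/2-d/\nu)}$.

With probability tending to one the weights are nonnegative. On this event, bracket $f_y$ between the functions at the two opposite corners of its level-$j_n$ cell. This gives
\[
|\mathbb G_n(f_y-f_{y^{(j_n)}})|\leq H_{j_n}+C\sqrt n\,2^{-j_n}.
\]
Chaining over the levels, for fixed $j<j_n$,
\[
\sup_y|\mathbb G_n(f_y-f_{y^{(j)}})|\leq2\sum_{j<i\leq j_n}H_i+Cn^{-1/6}.
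\]
The expectation of the right side is at most $C2^{-j(1/2-d/\nu)}+o(1)$. Thus the oscillation over the cells of a finite partition can be made arbitrarily small in probability. This implies asymptotic tightness \citep[Theorem 1.5.6]{vdVW1996}. \qed

\subsection*{Chi-squared limit of the likelihood ratio (Theorem~\ref{thm:LR})}

Write $Z_b=Z_b(\theta^*)$. Let $\varphi$ be the vector of efficient influence functions of the components of $g_{\theta^*}$, and let $\Sigma=\E(\varphi\varphi^\T)$. Since $\E(\varphi\mid X)=g_{\theta^*}(X)$, the matrix $\Sigma$ is positive definite.

By Theorem 2.1 of \citet{HMV2009}, the conclusion holds if
\begin{equation}\label{eq:hmv}
L^{-1/2}\sum_bZ_b\rightsquigarrow\cN(0,\Sigma),\qquad
L^{-1}\sum_bZ_bZ_b^\T\xrightarrow{P}\Sigma,\qquad
\max_b|Z_b|=o_P(\sqrt L),
\end{equation}
and the origin lies in the interior of the convex hull of the $Z_b$ with probability tending to one.

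The first condition follows from \eqref{eq:genA}, applied to the union of the blocks. For the other two, let $Z_b^0=m^{-1/2}\sum_{t\in I_b}\varphi(O_t)$. Applying \eqref{eq:genA} to each block gives
\[
L^{-1}\sum_b|Z_b-Z_b^0|^2=o_P(1),
\]
so it suffices to verify them for the $Z_b^0$. These vectors are independent and identically distributed with covariance $\Sigma$, and they converge in law to $\cN(0,\Sigma)$. Their squared norms are therefore uniformly integrable. This gives both the law of large numbers and the bound on the maximum.

Finally, suppose that the origin is not in the interior of the convex hull. Then some unit vector $w$ satisfies $w^\T Z_b\geq0$ for all $b$, and
\[
\sum_b(w^\T Z_b)^2\leq\max_b|Z_b|\cdot\Big|\sum_bZ_b\Big|=o_P(L).
\]
By the second condition in \eqref{eq:hmv}, this event has probability tending to zero. \qed

\end{document}
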